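\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{\bf Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\GOI}{\mathrm{GOI}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{On the Nazarov--Sodin constant of isotropic\\ Gaussian random fields in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the mean number per unit volume of connected components of the zero set of an isotropic Gaussian field on $\R^N$. Using Gaussian Orthogonally Invariant matrices and their Schur complements, we determine it up to a factor $1+o(1)$ as $N\to\infty$. The result covers the scaling limits of Kostlan polynomials and of all band-limited ensembles except the monochromatic one. For Kostlan polynomials it shows that the upper bound of Gayet and Welschinger is too large by an exponential factor. We also prove that almost every component is a small sphere, which identifies the high-dimensional limit of the laws of Sarnak and Wigman.
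\end{abstract}

\section{Introduction}

Nazarov and Sodin proved a law of large numbers for the number of connected components of a Gaussian nodal set, first for spherical harmonics in 2009 \cite{NS09} and later for general smooth fields \cite{NS16}. The constant in this law governs the number of nodal domains of random waves. It also governs the number of components of a random real algebraic hypersurface, a statistical form of Hilbert's sixteenth problem; see \cite{LL15,SW19,Le24} for background. Counting components is not a local problem, and the constant is not known explicitly for any of the standard ensembles in dimension $N\ge2$.

In this paper we find its asymptotics in high dimensions, with a tool from the study of critical points. Cheng and Schwartzman \cite{CS18} observed that the Hessian of an isotropic field, given the value of the field, is a shifted Gaussian Orthogonally Invariant (GOI) matrix in the sense of Mallows \cite{Ma61}. For fields with isotropic increments, Auffinger and Zeng \cite{AZ23} and Xu, Yang and Zeng \cite{XYZ23} split off one row and one column of the conditioned Hessian. The remaining block is again invariant, and the Schur complement controls the determinant and the index. We show that this reduction, applied to maxima of nearly zero height, counts nodal components.

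Let $f$ be a smooth centered Gaussian field on $\R^N$ with
\[
\E[f(x)f(y)]=B_N(\|x-y\|^2),\qquad \mu_k:=(-2)^kB_N^{(k)}(0),
\]
scaled so that $\mu_0=\mu_1=1$. The Nazarov--Sodin constant is
\[
\nu_N=\lim_{R\to\infty}\frac{\E\,\#\{\text{components of }f^{-1}(0)\text{ contained in }\mathbb B_R\}}{|\mathbb B_R|},
\]
where $\mathbb B_R$ is the centered ball of radius $R$. The density of a translation invariant class of compact components is defined in the same way. Two examples are of main interest.
\begin{enumerate}
\item The Bargmann--Fock field, $B_N(r)=e^{-r/2}$. It is the scaling limit of the Kostlan polynomial of degree $d$ in $N+1$ variables, whose covariance is $\langle x,y\rangle^d$. By \cite{NS16}, the zero set of this polynomial in $\R P^N$ has on average $(a_N+o(1))d^{N/2}$ components as $d\to\infty$, where
\[
a_N=V_N\nu_N,\qquad V_N=\mathrm{vol}(\R P^N)=\pi^{(N+1)/2}/\Gamma\big(\tfrac{N+1}2\big).
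\]
\item Band-limited fields, whose spectral measure is uniform on $\{\alpha r_N\le\|\xi\|\le r_N\}$ for a fixed $\alpha\in[0,1)$. The case $\alpha=0$ describes real Fubini--Study polynomials. Sarnak and Wigman \cite{SW19} use the normalization $\beta_{N,\alpha}=(2\pi)^N\nu_N/|\mathbb B_{r_N}|$.
\end{enumerate}

The published bounds do not determine even the order of $\log\nu_N$. For Kostlan polynomials, Gayet and Welschinger obtained by Morse theory an upper bound in terms of random symmetric matrices, which decays like $e^{-N^2/C}$ \cite{GW16a}. By the barrier method they obtained a lower bound with constant $\exp(-2e^{70N})$, and remarked that it is far from optimal \cite{GW14}. For $\alpha=0$ there are upper bounds in \cite{FLL15,GW17}, and the lower bound in \cite{GW16b} has constant $\exp(-\exp(257N^{3/2}))$. The shape of a typical component is also unknown. Sarnak and Wigman proved that the diffeomorphism types and the nestings of components have limit laws that charge every atom, and they raised the problem of learning more about these laws.

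Let $\rho(u)\,du$ be the mean number per unit volume of local maxima of $f$ with height in $du$. This is an explicit Kac--Rice quantity \cite{CS18,KMI26}. We prove that, for both examples and for a class of fields containing them,
\begin{equation}\label{intro}
\nu_N\sim\mathfrak a\,\frac{\rho(0)^4}{\rho'(0)^3}\qquad\text{as }N\to\infty,
\end{equation}
where $\mathfrak a\in(0,\infty)$ is a universal constant defined from the hard edge of Wishart matrices. Moreover, all but a vanishing proportion of the components are spheres of diameter at most $CN^{-3/2}\log N$ with no other component inside.

The reason is that a maximum of nearly zero height has very small Hessian eigenvalues. In those directions the cubic term creates a low pass, and the maximum has a nodal domain of its own only if the pass lies below zero. The main difficulty is to discard domains with high maxima, because high maxima are vastly more numerous and lead to a percolation problem. We avoid it by running the Morse argument of \cite{GW16a} at a small positive level, which leaves room for a local escape path.

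Section \ref{sec2} proves \eqref{intro} (Theorem \ref{main}). Section \ref{sec3} evaluates the formula for Kostlan polynomials (Theorem \ref{kostlan}) and for band-limited fields (Theorem \ref{band}).

\section{Asymptotics for isotropic Gaussian fields on $\R^N$}\label{sec2}

Throughout, $N$ is large. The letter $C$ denotes constants that may change from line to line and depend only on the constant $L$ of Assumption \ref{A1} below.

\subsection{A conditioned GOI matrix model}

A centered Gaussian symmetric $n\times n$ matrix $M$ is $\GOI(c)$ if
\[
\E[M_{ij}M_{kl}]=\tfrac12(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})+c\,\delta_{ij}\delta_{kl}.
\]
The case $c=0$ is the GOE. For $\kappa_n:=1+nc>0$, the eigenvalues $\lambda_1<\dots<\lambda_n$ have density \cite{CS18}
\begin{equation}\label{goi}
\frac1{K_n\sqrt{\kappa_n}}\exp\Big\{-\frac12\sum_j\lambda_j^2+\frac c{2\kappa_n}\Big(\sum_j\lambda_j\Big)^2\Big\}\prod_{i<j}(\lambda_j-\lambda_i),\qquad K_n=2^{n/2}\prod_{j=1}^n\Gamma(j/2).
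\end{equation}
In this subsection we fix $c=c_N$ such that $\kappa:=\kappa_N\in[1/N,1]$, and we take $n\in\{N-1,N\}$. Then $c\le0$, $\kappa\le\kappa_n\le2\kappa$ and $|c|\le\kappa_n$. Put
\[
\sigma^2=\frac2{1-2c},\qquad \theta=\sqrt\kappa\,N^{-3/2},\qquad q(A,E)=\frac1{\sigma^2}\Big(\tr AE+\frac{|c|}{\kappa_n}\tr A\,\tr E\Big),
\]
and $q(A)=q(A,A)$. The matrix $\sigma M$ has density proportional to $e^{-q/2}$. Let
\[
J_n=\E[\det(\sigma M);\,M>0],
\]
and let $\Q_n$ be the law with density proportional to $\det A\,e^{-q(A)/2}\mathbf 1\{A>0\}$. Under $\Q_n$,
\begin{equation}\label{basic}
q(A)\sim\chi^2_{n(n+3)/2},\qquad \tr A\le C\theta N^2\sqrt{q(A)},\qquad \E\tr A^{-1}=\frac{\E\tr A}{\sigma^2\kappa_n}\le\frac C\theta .
\end{equation}
The first statement follows from homogeneity and polar coordinates, and the second from $q(A)\ge(\tr A)^2/(\sigma^2n\kappa_n)$. The third is an integration by parts in the direction $I$, since the density vanishes on the boundary of the cone.

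Let $W_k=GG^{\mathsf T}$, where $G$ is a $k\times(k+3)$ standard Gaussian matrix. Its density is proportional to $\det W\,e^{-\tr W/2}$. Szarek \cite{Sz91} proved that for $j\le k/2$, the $j$th smallest singular value of a square $k\times k$ standard Gaussian matrix is within a factor $C$ of $j/\sqrt k$, with probability at least $1-Ce^{-j^2/C}$. By interlacing,
\begin{equation}\label{szarek}
\PP\big(j^2/C\le k\lambda_j(W_k)\le Cj^2\big)\ge1-Ce^{-j^2/C},\qquad 1\le j\le k/4 .
\end{equation}

\begin{lemma}\label{soft}
Let $\Lambda\ge1$ and $m=\lfloor\min\{\sqrt\Lambda,N/10\}\rfloor$. With $\Q_n$-probability at least $1-Ce^{-\Lambda/C}$,
\[
q(A)\le3(N^2+\Lambda)\qquad\text{and}\qquad\lambda_m(A)\le C\Lambda\theta .
\]
\end{lemma}
\begin{proof}
The first bound is a $\chi^2$ tail estimate. If $\sqrt\Lambda>N/10$, the second follows from \eqref{basic} and $\lambda_m\le2\tr A/n$.

Suppose that $\sqrt\Lambda\le N/10$. Let $k=\lfloor n/2\rfloor$, condition on $\lambda_{k+1},\dots,\lambda_n$, and put $\gamma=\sum_{j>k}\lambda_j^{-1}$. The conditional density of $(\lambda_1,\dots,\lambda_k)$ is proportional to the eigenvalue density of $W_k/(2\gamma)$ times
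\[
e^{-q(A)/2}\,\mathbf 1\{\lambda_k<\lambda_{k+1}\}\prod_{i\le k}\Big(e^{\gamma\lambda_i}\prod_{j>k}(\lambda_j-\lambda_i)\Big).
\]
This factor is nonincreasing in each $\lambda_i$, $i\le k$. The density of the ordered Wishart eigenvalues is log-supermodular, because $\partial_i\partial_j\log(\lambda_j-\lambda_i)>0$ and the ordered chamber is a lattice. By the FKG inequality \cite{KR80}, $\lambda_m$ is therefore stochastically smaller than $\lambda_m(W_k)/(2\gamma)$. So \eqref{szarek} gives $\lambda_m\le Cm^2/(N\gamma)$ outside an event of probability $Ce^{-m^2/C}$. Finally, the first bound and \eqref{basic} give $\gamma\ge(n-k)^2/\tr A\ge1/(CN\theta)$.
\end{proof}

The next two lemmas use the block reduction of \cite{AZ23,XYZ23}.

\begin{lemma}\label{compare}
We have $J_{N-1}\le\exp(CN\log N+CN/\kappa)\,J_N$.
\end{lemma}
\begin{proof}
For $M$ of size $N$, write $\sigma M=\left(\begin{smallmatrix}a&y^{\mathsf T}\\ y&A'\end{smallmatrix}\right)$. The block $A'/\sigma$ is $\GOI(c)$. The vector $y$ has covariance $\frac{\sigma^2}2I$ and is independent of $(a,A')$. Given $A'$, the entry $a$ is Gaussian with mean $c\tr A'/\kappa_{N-1}$ and variance $\sigma^2\kappa/\kappa_{N-1}\in[\frac12,2]$. The Schur complement formula gives
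\[
J_N/J_{N-1}=\E\big(a-y^{\mathsf T}A'^{-1}y\big)_+,
\]
where $A'$ now has law $\Q_{N-1}$ and the conditional law of $(a,y)$ is unchanged. By \eqref{basic} and $\theta\ge N^{-2}$, with probability at least $1/4$ we have $q(A')\le2N^2$ and $\lambda_1(A')\ge N^{-3}$. The conditional mean of $a$ is then at most $C\sqrt{N/\kappa}$ in absolute value. Hence $\{2<a<3,\ \|y\|^2\le N^{-3}\}$ has conditional probability at least $\exp(-CN/\kappa-CN\log N)$. On this event the Schur complement is at least $1$.
\end{proof}

Define
\begin{equation}\label{eps}
\eps=\eps_N=\big(2\,\E_{\Q_N}\tr A^{-1}\big)^{-1}.
\end{equation}
By \eqref{basic} and Lemma \ref{soft} with a large fixed $\Lambda$, we have $\theta/C\le\eps\le C\theta$. We regard the spectrum of a nonnegative matrix as a decreasing sequence, padded with zeros. The idea of recovering it from corners goes back to \cite{OV96}; see \cite{As19} for complex inverse Wishart matrices.

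\begin{lemma}\label{edge}
Let $A\sim\Q_N$. The spectra of $\eps A^{-1}$ and of $(NW_N)^{-1}$ converge in law in $\ell^1$ to the same random sequence $\mathsf x=(\mathsf x_j)_{j\ge1}$, and $\mathsf x_1>0$ almost surely.
\end{lemma}
\begin{proof}
Write $X_{[k]}$ for the upper left $k\times k$ corner of $X$.

\emph{Step 1: corners.} Fix $k$; constants in this step may depend on $k$. For a symmetric $k\times k$ matrix $E$, let $\hat E$ be its extension by zeros to size $N$. Let $S=((A^{-1})_{[k]})^{-1}$ be the Schur complement and $A^\circ=A-\hat S$. The matrix $A^\circ$ is nonnegative and depends only on the entries of $A$ outside the corner. Given these entries, $S$ has density proportional to
\begin{equation}\label{schur}
\det S\,\exp\big\{-q(A^\circ,\hat S)-\tfrac12q(\hat S)\big\}\mathbf 1\{S>0\}.
\end{equation}
Rescaling $S$ in the integral of \eqref{schur} gives $\E[q(A^\circ,\hat S)+q(\hat S)]=k(k+3)/2$. Both terms are nonnegative, so $S$ is tight.

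Put $b=1/(N\eps)$, which tends to infinity. By orthogonal invariance and \eqref{basic}, $\E q(A,\hat E)=\frac b2\tr E$. Since $\log\det$ is concave, the Brascamp--Lieb inequality \cite{BL76} gives $\mathrm{Var}\,q(A,\hat E)\le q(\hat E)\le C\|E\|^2$. Thus $q(A^\circ,\hat E)/b\to\frac12\tr E$ in probability for every $E$. Dominated convergence in \eqref{schur} shows that $bS$ converges in law to $W_k$. In other words,
\begin{equation}\label{corner}
N(\eps A^{-1})_{[k]}\Longrightarrow W_k^{-1}.
\end{equation}
The same computation for the Wishart density shows that $(W_N^{-1})_{[k]}$ has exactly the law of $W_k^{-1}$.

\emph{Step 2: from corners to spectra.} Let $X\ge0$ be an orthogonally invariant $N\times N$ random matrix with $\E\tr X=\frac12$. Let $\mathsf e(X)\in\ell^2\times\R$ consist of its spectrum and its trace. Given the spectrum of $X$, we may take $X$ diagonal and realize the spectrum of $X_{[k]}$ as that of $X^{1/2}\Pi X^{1/2}$, with $\Pi$ a uniform projection of rank $k$. The entries of $\frac Nk\Pi-I$ are centered with variance at most $2/k$. The Hoffman--Wielandt inequality then gives
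\begin{equation}\label{hw}
\E\big\|\mathsf e(X)-\mathsf e\big(\tfrac NkX_{[k]}\big)\big\|\le\sqrt{2/k}.
\end{equation}
For $X=(NW_N)^{-1}$, this shows that the laws of $\mathsf e((kW_k)^{-1})$ form a Cauchy sequence in the Wasserstein distance. Let $(\mathsf x,\mathsf t)$ have the limit law. For $X=\eps A^{-1}$, \eqref{corner} and \eqref{hw} show that $\mathsf e(X)$ has the same limit.

By \eqref{szarek}, the eigenvalues of $(kW_k)^{-1}$ from the $j$th on sum to at most $C/j$, with probability at least $1-Ce^{-j^2/C}$. Hence $\mathsf t=\sum_j\mathsf x_j$, and Scheff\'e's lemma gives convergence in $\ell^1$. The upper bound in \eqref{szarek} gives $\mathsf x_1>0$.
\end{proof}

The points $1/\mathsf x_j$ form a hard edge process for real Wishart matrices \cite{RR09}. Let $g_{ijk}$ be independent standard Gaussian variables, independent of $\mathsf x$, and define
\begin{equation}\label{S}
\mathsf S=\sup_{\|z\|_{\ell^2}\le1}\sum_{i,j,k}g_{ijk}\sqrt{\mathsf x_i\mathsf x_j\mathsf x_k}\,z_iz_jz_k,\qquad \mathsf h=\frac1{9\mathsf S^2},\qquad \mathfrak a=\frac1{36}\E[\mathsf S^{-2}].
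\end{equation}
The supremum is at most the Hilbert--Schmidt norm of the coefficients, whose conditional second moment is $\|\mathsf x\|_{\ell^1}^3$. Thus $0<\mathsf S<\infty$ almost surely. The same bound, applied to differences, shows that the conditional law of $\mathsf S$ depends continuously on $\mathsf x\in\ell^1$.

\subsection{The Kac--Rice formula near the zero level}

We consider a sequence of fields, one for each $N$, satisfying the following conditions.

\begin{assumption}[Regularity]\label{A1}
There is a constant $L$ such that $\mu_k\le L^k$ for all $k$, and $|\mu_k-1|\le L/N$ for $k=2,3,4$.
\end{assumption}

\begin{assumption}[Nondegeneracy]\label{A2}
With $c=(\mu_2-1)/(2\mu_2)$, we have $1/N\le1+Nc\le1$.
\end{assumption}

We use the notation of the previous subsection with this $c$, so that $\sigma^2=2\mu_2$. By Assumption \ref{A1}, $f$ is the sum of its Taylor series. The covariance of two derivatives at $0$ of total order $2k$ is $\mu_k$ times its value for the Bargmann--Fock field. The even and odd parts of $f$ are independent.

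Consider the restriction of $f$ to $\R^n$, $n\in\{N-1,N\}$, which has the same $\mu_k$. Given $f(0)=u$ and $\nabla f(0)=0$, the matrix $A=-\nabla^2f(0)$ is distributed as $\sigma M+uI$ with $M\sim\GOI(c)$. In particular,
\begin{equation}\label{rho}
\rho(u)=(2\pi)^{-(N+1)/2}e^{-u^2/2}\,\E[\det(\sigma M+uI);\ \sigma M+uI>0],\qquad n=N.
\end{equation}
Let $\PP_{n,u}$ be the following law on functions on $\R^n$. First draw $A$ from $\Q_n$. Then draw $f$ from its Gaussian conditional law given $f(0)=u$, $\nabla f(0)=0$ and $\nabla^2f(0)=-A$. The shift by $uI$ and the density of $f(0)$ produce the weight
\[
Z_u=\exp\Big\{\frac{u\tr A}{\sigma^2\kappa_n}-\frac{nu^2}{2\sigma^2\kappa_n}-\frac{u^2}2\Big\}.
\]

We apply the weighted Kac--Rice formula \cite[Theorem 6.4]{AW09}. It extends from continuous weights to Borel sets $\mathcal E$ of functions, since both sides are finite measures. The local maxima $p$ with $f(p)\in du$ and $f(p+\cdot)\in\mathcal E$ have intensity
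\begin{equation}\label{KR1}
\rho(0)\,\E_{N,u}[Z_u;\mathcal E]\,du,\qquad\text{where }\rho(0)=(2\pi)^{-(N+1)/2}J_N .
\end{equation}
Together with \eqref{basic} and \eqref{eps}, this gives
\begin{equation}\label{deriv}
\rho'(0)=\rho(0)/(2\eps).
\end{equation}

Call $p$ a \emph{horizontal maximum at level $u$} if $f(p)=u$ and $p$ is a local maximum of $f$ on the hyperplane $p+\R^{N-1}$. Such points are zeros of $(f-u,\partial_1f,\dots,\partial_{N-1}f)$. The Jacobian there is $|\partial_Nf|$ times the determinant of the horizontal Hessian, up to sign. The variable $\partial_Nf(0)$ is standard Gaussian and independent of $f|_{\R^{N-1}}$. Hence the horizontal maxima at level $u$ with $f(p+\cdot)|_{\R^{N-1}}\in\mathcal E$ have intensity
\begin{equation}\label{KR2}
2(2\pi)^{-(N+1)/2}J_{N-1}\,\E_{N-1,u}[Z_u;\mathcal E].
\end{equation}
For a fixed $u$, the zeros counted in \eqref{KR1} and \eqref{KR2} are almost surely nondegenerate, and $0$ is a regular value of $f$ \cite[Chapter 6]{AW09}.

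Under $\PP_{n,u}$, write
\[
f(x)=u-\tfrac12\langle x,Ax\rangle+\sum_{k\ge3}T_k(x),
\]
with $T_k$ homogeneous of degree $k$. Put $\|T_k\|=\max_{\|v\|=1}|T_k(v)|$. By Banach's theorem \cite{Ba38}, this equals the norm of the associated symmetric multilinear form.

The cubic term is independent of the even part of $f$ and has covariance
\[
\tfrac16\mu_3\langle x,y\rangle^3+\tfrac14(\mu_3-\mu_2^2)\|x\|^2\|y\|^2\langle x,y\rangle .
\]
On a larger probability space we may therefore write
\begin{equation}\label{cubic}
T_3(x)=\sqrt{\mu_3}\,F(x)+\beta\|x\|^2\langle\eta,x\rangle,\qquad F(x)=6^{-1/2}\sum_{i,j,k\le n}g_{ijk}x_ix_jx_k .
\end{equation}
Here $\beta=\frac12|\mu_3-\mu_2^2|^{1/2}\le CN^{-1/2}$, the vector $\eta$ is standard Gaussian, and $(F,\eta)$ is independent of the even part. Indeed, if $\mu_3\ge\mu_2^2$, take $F$ and $\eta$ independent. Otherwise take $\eta$ independent of $T_3$ and define $F$ by the first identity.

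\begin{lemma}\label{higher}
Let $0\le u\le1$, $\Lambda\ge1$ and $D=N+\sqrt\Lambda$. Condition $\PP_{n,u}$ on a value of $A$ with $q(A)\le3(N^2+\Lambda)$, and fix orthonormal vectors $v_1,\dots,v_p$. Each of the following has conditional probability at least $1-Ce^{-\Lambda}$:
\[
\text{\rm(a)}\ \ \|T_k\|\le C^kD\ \text{ for all }k\ge4,\qquad\qquad \text{\rm(b)}\ \ \max_{i\le p}T_4(v_i)\ge-CD/\sqrt p .
\]
\end{lemma}
\begin{proof}
The conditioning value $(u,0,-A)$ has squared norm $u^2+q(A-uI)\le CD^2$ with respect to the inverse covariance. Thus a linear functional of $f$ with unconditional variance $s^2$ has conditional mean at most $CDs$ in absolute value, and conditional variance at most $s^2$.

For a unit vector $v$, the unconditional variance of $T_k(v)$ is $\mu_k(2k-1)!!/k!^2\le(2L)^k$. So $|T_k(v)|\le(2L)^{k/2}(C+3k)D$ except with probability $2e^{-4k^2D^2}$. The norm $\|T_k\|$ is at most twice the maximum over a $\frac1{2k}$-net of the sphere, which can be chosen with at most $(5k)^N$ points. A union bound proves (a).

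The functional $\frac{24}p\sum_iT_4(v_i)-3\mu_2f(0)$ has unconditional variance $\mu_4(9+96/p)-9\mu_2^2$. By Assumption \ref{A1} this is at most $C/p$. Since $u\ge0$, (b) follows.
\end{proof}

\subsection{Escape from a low maximum}

We say that a function is \emph{trapped} at $p$ if there is no segment from $p$ on which the function is positive and at whose other end it is larger than at $p$. Let $\mathcal T$ be the event that $f$ is trapped at $0$, and put
\[
\Lambda_*=\frac N\kappa\log^2N,\qquad u_*=\Lambda_*^{11/4}\theta^3 .
\]

\begin{lemma}\label{escape}
Let $n\in\{N-1,N\}$ and $u=\Lambda^{11/4}\theta^3$ with $0<\Lambda\le\Lambda_*$. Then
\[
\E_{n,u}[Z_u^2]\le e^{Cu/\theta}\qquad\text{and}\qquad\E_{n,u}[Z_u;\mathcal T]\le Ce^{-\Lambda/C}.
\]
\end{lemma}
\begin{proof}
We write $\lesssim$ for inequality up to a constant times a fixed power of $\log N$. Since $\Lambda\lesssim N/\kappa$ and $\kappa\ge1/N$, we have $u\lesssim N^{-1/2}$ and $u/\theta\lesssim\Lambda N^{-1/2}$. In particular $u\le1$ and $u/\theta\le N^2$.

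By \eqref{basic}, $Z_u^2\le e^{s\sqrt{q(A)}}$ with $s=Cu/(N\theta)$. Gaussian concentration gives $\E e^{s\sqrt{q(A)}}\le e^{sN+s^2/2}$, which proves the first bound. As $u/\theta=o(\Lambda)$, by Cauchy--Schwarz it remains to prove $\PP_{n,u}(\mathcal T)\le Ce^{-\Lambda/C}$. We may assume that $\Lambda$ exceeds a large constant. Each of the events used below fails with probability at most $Ce^{-\Lambda/C}$.

Take $m$ as in Lemma \ref{soft} and $p=\lfloor\sqrt m\rfloor$. Note that $m^2\le\Lambda\le Cm^2\log^2m$. Let $V$ be the span of the first $m$ eigenvectors of $A$. By Lemma \ref{soft}, $q(A)\le3(N^2+\Lambda)$ and $\langle v,Av\rangle\le\ell:=C\Lambda\theta$ for unit vectors $v\in V$.

Let $\mathsf F$ be the symmetric tensor of $F|_V$. Since $F$ is orthogonally invariant and independent of $V$, the variable $6\|\mathsf F\|_\HS^2$ is $\chi^2$ with $\binom{m+2}3$ degrees of freedom. The map $v\mapsto\mathsf F(v,\cdot,\cdot)$ is an average of Gaussian matrices of size $m^2\times m$. We may therefore assume that
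\[
\|\mathsf F\|_\HS^2\ge m^3/72,\qquad \max_{v\in V,\,\|v\|=1}\|\mathsf F(v,\cdot,\cdot)\|_\HS^2\le C\Lambda .
\]
Restricting $\mathsf F$ to a subspace $V'\subset V$ of codimension at most $p$ lowers $\|\mathsf F\|_\HS^2$ by at most $Cp\Lambda\le Cm^{5/2}\log^2m$. Hence every such $V'$ satisfies
\[
\|F|_{V'}\|\ge m^{-1}\|\mathsf F|_{V'}\|_\HS\ge\sqrt m/10 .
\]
Choosing maximizers one after another, we get orthonormal vectors $v_1,\dots,v_p\in V\cap\eta^\perp$ with $F(v_i)\ge\sqrt m/10$. By \eqref{cubic}, $T_3(v_i)\ge\sqrt m/11$.

Given $A$, these vectors are independent of the even part of $f$. Lemma \ref{higher} thus provides one of them, say $v$, such that for $0\le t\le1/C$,
\[
f(tv)\ge u-\frac\ell2t^2+\frac{\sqrt m}{11}t^3-CD\big(m^{-1/4}t^4+t^5\big).
\]
Let $t_0=20\ell/\sqrt m$. We have $D\lesssim N$, $\sqrt\Lambda\lesssim m$ and $t_0\lesssim\Lambda^{3/4}\theta\lesssim N^{-1/2}$. It follows that
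\[
\frac{Dt_0}{m^{3/4}}\lesssim\Lambda^{3/8}\theta N\lesssim N^{-1/8},\qquad \frac{Dt_0^2}{m^{1/2}}\lesssim\Lambda^{5/4}\theta^2N\lesssim N^{-1/2}.
\]
Therefore
\[
f(tv)\ge u-\frac\ell2t^2+\frac{\sqrt m}{20}t^3,\qquad 0\le t\le t_0 .
\]
The right side is positive on $[0,t_0]$, because $\ell t_0^2/2=C\Lambda^3\theta^3/m<u$ for large $\Lambda$. At $t_0$ it equals $u+\ell t_0^2/2>u$. So $f$ is not trapped at $0$.
\end{proof}

\subsection{The number of nodal components}

A nodal domain is a connected component of $\{f\ne0\}$. By the Jordan--Brouwer theorem, sending a bounded nodal domain to its outer boundary is a bijection onto the compact components of $f^{-1}(0)$. The \emph{height} of a compact component is the maximum of $|f|$ on the corresponding domain. We call a component \emph{round} if it is diffeomorphic to $S^{N-1}$, has diameter at most $\eps\log N$, and is the whole boundary of a star-shaped nodal domain containing exactly one critical point.

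\begin{theorem}\label{main}
Under Assumptions \ref{A1} and \ref{A2}, the constant $\mathfrak a$ of \eqref{S} is finite and positive, and
\[
\nu_N\sim\mathfrak a\,\frac{\rho(0)^4}{\rho'(0)^3}\qquad\text{as }N\to\infty,
\]
with $\rho$ given by \eqref{rho}. The round components have density $(1-o(1))\nu_N$. For each $w>0$, the proportion of components of height at most $w\eps^3$ tends to $\E\min\{w,\mathsf h\}/\E\mathsf h$.
\end{theorem}
\begin{proof}
By the symmetry $f\mapsto-f$, the constant $\nu_N$ is twice the density of bounded domains on which $f>0$. Let $\Omega$ be such a domain.

\emph{Step 1: high domains.} Suppose that $\max_\Omega f>u_*$. Let $p$ maximize the coordinate $x_N$ on the compact set $\Omega\cap\{f\ge u_*\}$. Then $f\le u_*$ on $\Omega\cap(p+\R^{N-1})$, since otherwise that compact set would contain a point with larger $x_N$. So $p$ is a horizontal maximum at level $u_*$, and the restriction of $f$ to $p+\R^{N-1}$ is trapped at $p$. Different domains give different points. By \eqref{KR2} and Lemmas \ref{compare} and \ref{escape}, these domains have density at most
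\begin{equation}\label{high}
C\rho(0)\exp\big\{CN\log N+CN/\kappa-\Lambda_*/C\big\}=o\big(\rho(0)\eps^3\big).
\end{equation}

\emph{Step 2: the local picture.} Fix $w>0$ that is not an atom of $\mathsf h$, put $u=w\eps^3$, and work under $\PP_{N,u}$. Let $X=\eps A^{-1}$ and
\[
g(z)=\eps^{-3}f(\eps X^{1/2}z)=w-\tfrac12\|z\|^2+F(X^{1/2}z)+R(z).
\]
Put $s=\max_{\|z\|=1}F(X^{1/2}z)$ and $h=1/(54s^2)$. By Lemma \ref{edge} and the orthogonal invariance of $F$, the variable $\sqrt6\,s$ converges in law to $\mathsf S$. Thus $h$ converges in law to $\mathsf h$, and $s$ and $1/s$ are tight.

The remainder is
\[
R(z)=(\sqrt{\mu_3}-1)F(X^{1/2}z)+\beta\|X^{1/2}z\|^2\langle X^{1/2}\eta,z\rangle+\sum_{k\ge4}\eps^{k-3}T_k(X^{1/2}z).
\]
The variables $\|X\|$ and $\|X^{1/2}\eta\|$ are tight, because $\E\tr X=\frac12$. Also $\mu_3\to1$, $\beta\to0$ and $\eps N\to0$. By Lemma \ref{higher}(a) with $\Lambda=N$,
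\[
\tau:=\sup_{\|z\|\le1/s}\|\nabla^2R(z)\|\to0\qquad\text{in probability}.
\]
Assume that $\tau<1$. There are two cases of interest.

First suppose that $w<(1-\tau)^3h$, and let $r=(1-\tau)/(3s)$. For every unit vector $v$,
\[
\frac d{dt}g(tv)\le-(1-\tau)t+3st^2<0\quad(0<t<r),\qquad g(rv)\le w-(1-\tau)^3h<0 .
\]
So each ray crosses the zero set exactly once in $\{\|z\|<r\}$, and does so transversally. The domain of the origin is star-shaped, is bounded by a sphere, and has no other critical point. In the original coordinates its diameter is at most $\eps\|X\|^{1/2}/s$. Its boundary is therefore round, outside an event of probability $o(1)$.

Next suppose that $w>(1+\tau)^3h$, and let $v$ attain $s$. For $0\le t\le1/s$,
\[
g(tv)\ge w-\frac{1+\tau}2t^2+st^3\ge w-(1+\tau)^3h>0,\qquad g(v/s)\ge w+\frac{1-\tau}{2s^2}>w .
\]
So $f$ is not trapped at $0$.

Let $\mathcal R$ be the event that the boundary of the domain of the origin is a round component. Then $\mathcal R\subset\mathcal T$, and the two cases show that both events have probability $\PP(\mathsf h>w)+o(1)$. Moreover $Z_u\to1$ in probability by \eqref{basic}, and $Z_u$ is bounded in $L^2$ by Lemma \ref{escape}. Hence
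\begin{equation}\label{limit}
\lim_{N\to\infty}\E_{N,w\eps^3}[Z_{w\eps^3};\mathcal R]=\lim_{N\to\infty}\E_{N,w\eps^3}[Z_{w\eps^3};\mathcal T]=\PP(\mathsf h>w).
\end{equation}

\emph{Step 3: conclusion.} If $\max_\Omega f\le u_*$, then $f$ is trapped at a highest point of $\Omega$. Conversely, distinct maxima at which $\mathcal R$ holds lie in distinct domains of bounded diameter. By \eqref{KR1} and \eqref{high},
\[
\int_0^{u_*/\eps^3}\E_{N,w\eps^3}[Z_{w\eps^3};\mathcal R]\,dw\le\frac{\nu_N}{2\rho(0)\eps^3}\le\int_0^{u_*/\eps^3}\E_{N,w\eps^3}[Z_{w\eps^3};\mathcal T]\,dw+o(1).
\]
Lemma \ref{escape} bounds both integrands by $C\exp(-w^{4/11}/C)$, and $u_*/\eps^3\to\infty$. By \eqref{limit} and dominated convergence, $\E\mathsf h<\infty$ and both integrals tend to $\E\mathsf h$. Thus
\[
\nu_N\sim2\rho(0)\eps^3\,\E\mathsf h ,
\]
which is the stated formula by \eqref{deriv} and \eqref{S}. The lower bound counts only round components, which proves the second claim. Restricting its integral to $(0,w)$ proves the third.
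\end{proof}

\section{Kostlan polynomials and band-limited fields}\label{sec3}

For the Bargmann--Fock field, $\mu_k=1$ for all $k$. Both assumptions hold, with $c=0$. Let $M_n$ be a GOE matrix of size $n$, and let $P_n=\PP(M_n>0)$.

\begin{theorem}\label{kostlan}
The limit $a_N$ of $d^{-N/2}$ times the expected number of components of a Kostlan hypersurface of degree $d$ in $\R P^N$ satisfies
\[
a_N\sim\frac{27\sqrt2}4\,\mathfrak a\,N^{-3}P_{N+1}\qquad\text{as }N\to\infty .
\]
\end{theorem}
\begin{proof}
Weight the law of $M_n$ by $(\det M_n)^e\mathbf 1\{M_n>0\}$, with $e\in\{0,1\}$. By the large deviation principle for log-gases on a half-line \cite[Section 5.5]{HP00}, the empirical spectral measure of $M_n/\sqrt n$ converges in probability to the equilibrium measure. By \cite{DM08}, this measure has density
\[
\frac{l+2y}{2\pi}\sqrt{\frac{l-y}y},\qquad 0<y<l=\sqrt{8/3},
\]
and its mean is $l^3/8=\sqrt{8/27}$. Under either weight, $\tr M_n^2$ is $\chi^2$ with $O(n^2)$ degrees of freedom. So the mean of $\tr M_n$ is asymptotic to $\sqrt{8/27}\,n^{3/2}$. The case $e=1$, together with \eqref{basic} and \eqref{deriv}, gives $\rho'(0)/\rho(0)\sim\frac2{3\sqrt3}N^{3/2}$.

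Next we differentiate $\PP(M_{N+1}>zI)$ at $z=0$ in two ways, by moving the endpoint of integration in \eqref{goi} and by shifting the matrix. This gives
\begin{equation}\label{shift}
\E[\det M_N;M_N>0]=\frac{K_{N+1}}{K_N}\E[\tr M_{N+1};M_{N+1}>0],\qquad \frac{K_{N+1}}{K_N}=\sqrt2\,\Gamma\Big(\frac{N+1}2\Big).
\end{equation}
The case $e=0$ now yields $V_N\rho(0)\sim\sqrt{8/27}\,N^{3/2}P_{N+1}$. Substituting both estimates into Theorem \ref{main} completes the proof.
\end{proof}

\begin{remark}
The upper bound of \cite{GW16a} for $a_N$ is $\pi^{-(N+1)/2}V_N\E[\det M_{N-1};M_{N-1}>0]$. By \eqref{shift}, it is asymptotic to $\sqrt{32/27}\,NP_N$. The known expansion \cite{DM08,BEMN11,BG13} has the form
\[
\log P_N=-\frac{\log3}4N^2+b_1N+b_2\log N+O(1).
\]
Hence $\log a_N\sim-\frac{\log3}4N^2$, and that upper bound exceeds $a_N$ by a factor of order $N^43^{N/2}$.
\end{remark}

For band-limited fields the parameter $c$ is negative and close to the degenerate value $-1/N$, so the GOI matrices are not GOE matrices. Let $\mu_{\mathcal C,N,\alpha}$ and $\mu_{X,N,\alpha}$ be the laws of \cite{SW19} for the diffeomorphism type and the nesting tree of a component. The mass of an atom is the density of the corresponding components divided by $\nu_N$.

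\begin{theorem}\label{band}
Fix $\alpha\in[0,1)$. Theorem \ref{main} applies to the band-limited field. As $N\to\infty$,
\[
\frac{\beta_{N,\alpha}}{\beta_{N,0}}\to1,\qquad \log\beta_{N,\alpha}=-\frac{N^2}4\log\frac N2-\frac{N^2}8+O(N\log N).
\]
Moreover, the mass of $S^{N-1}$ under $\mu_{\mathcal C,N,\alpha}$ and the mass of the one-vertex tree under $\mu_{X,N,\alpha}$ tend to $1$.
\end{theorem}
\begin{proof}
If $\xi$ is distributed according to the spectral measure, then $\mu_k=\E\|\xi\|^{2k}/\prod_{j=0}^{k-1}(N+2j)$. For $\alpha=0$ this gives
\[
r_N^2=N+2,\qquad \mu_k=\prod_{j=1}^k\frac{N+2}{N+2j},\qquad c=-\frac1{N+2},\qquad \kappa=\frac2{N+2}.
\]
For general $\alpha<1$ we have $r_N^2\le N+2$, and $r_N^2,\mu_2,\mu_3,\mu_4,\kappa$ differ from these values by $O(N\alpha^N)$. So both assumptions hold for large $N$. The statements on the two laws follow because almost all components are round.

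Up to normalizing factors, $\rho(0)$ and $\rho'(0)$ are integrals over the positive cone of $e^{-q/2}$ times a positive homogeneous function of degree at most $N+1$. Changing $\alpha$ multiplies $q$ by a factor $1+o(N^{-2})$, uniformly. It therefore changes both quantities by a factor $1+o(1)$, and $\beta_{N,\alpha}\sim\beta_{N,0}$.

Finally let $\alpha=0$, $d_N=N(N+3)/2$ and $U=W_N/\tr W_N$. The exponent in \eqref{goi} is $-\frac12\tr M^2-\frac14(\tr M)^2$. We integrate out the trace and use the Wishart normalization, which gives
\[
\E[\det M;M>0]=\frac{\sqrt{\pi/\kappa}\,\prod_{j=1}^N\Gamma(\frac{j+3}2)}{(2\pi)^{N/2}\,\Gamma(\frac{d_N+1}2)}\;\E\big[(1+2\tr U^2)^{-d_N/2}\big].
\]
Since $\E\tr U^2=2/(N+1)$, Jensen's inequality places the last expectation between $e^{-CN}$ and $1$. Also $\eps$ is of order $N^{-2}$ and $|\mathbb B_{r_N}|=e^{O(N)}$. Stirling's formula now gives the stated expansion.
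\end{proof}

\begin{remark}
Assumption \ref{A2} excludes the monochromatic wave, for which $\kappa=0$. Its Hessian is traceless on the zero set, so $\rho(0)=0$ and the small components described here do not occur. The constant $\mathfrak a$ is the same for all fields covered by Theorem \ref{main}, but we do not know a closed form for it.
\end{remark}

\end{document}
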